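\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{claimA}{Claim A}
\newtheorem*{claimB}{Claim B}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Sb}{\overline{S}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\ep}{\epsilon}

\title[Simplicial volume of complete affine manifolds]{Simplicial volume and entropy of complete flat pseudo-Riemannian, symplectic, and complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

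\begin{document}

\begin{abstract}
We prove that a closed, complete affine manifold has zero simplicial volume and zero $L^2$-Betti numbers if it carries a parallel pseudo-Riemannian metric, a parallel symplectic form, or a parallel complex structure. This settles a conjecture of Bucher, Connell, and Lafont for complete manifolds with these three geometries, in every dimension and signature. The proof combines an entropy bound for proper affine actions with a natural map on symmetric spaces of arbitrary rank. The same map extends to $\SO(p,q)$, with the sharp constant, Kapovich's relation between homology and critical exponent of Kleinian groups.
\end{abstract}

\maketitle

\section{Introduction}

Bieberbach's theorem gives a full understanding of closed flat Riemannian manifolds. In particular, every such manifold has the following features:
\begin{enumerate}[(a)]
\item \emph{Fundamental group:} It is virtually abelian.
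\item \emph{Collapse:} The manifold has metrics of bounded curvature and arbitrarily small volume.
\item \emph{Vanishing:} The simplicial volume and the $L^2$-Betti numbers are zero.
\end{enumerate}

Much less is known when the metric is indefinite, or when there is no metric at all. A \emph{complete affine manifold} is a quotient
\[
\mathsf{N}=V/\Gamma ,
\]
where $V$ is a real vector space of dimension $n\ge1$ and $\Gamma<\Aff(V)$ acts freely and properly discontinuously. Geodesically complete flat pseudo-Riemannian manifolds are the basic examples. Margulis \cite{Mar} discovered that $\Gamma$ can be a non-abelian free group. For closed $\mathsf{N}$, the expected substitute for (a) is the \emph{Auslander conjecture}, which says that $\Gamma$ is virtually polycyclic. It is known for $n\le 6$ \cites{FG,AMS6}, and for flat metrics of signature $(p,1)$ \cite{GK} and $(p,2)$ \cite{AMS2}, among other cases. It is open for metrics of general signature.

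The Auslander conjecture would imply (c). Kostant and Sullivan \cite{KS} proved unconditionally that $\chi(\mathsf{N})=0$. Bucher, Connell, and Lafont \cite{BCL} conjectured that closed affine manifolds have zero simplicial volume, and they proved it for $\mathsf{N}$ when $\Gamma$ contains a non-trivial translation. Casali and Moraschini \cite{CM} extended this to the case where $\Gamma$ has an infinite amenable normal subgroup.

In this paper we prove (c), and a topological form of (b), without any assumption on the normal subgroups of $\Gamma$. We first fix some terminology, and then present the results.

\subsection*{Levi factors}
Let $\Gamma<\Aff(V)$ be finitely generated and properly discontinuous. Its \emph{Levi factor} is a maximal connected semisimple subgroup $S$ of the Zariski closure of $\Gamma$. It is unique up to conjugation and it fixes a point, so $V$ is an $S$-module. Up to finite index, $\Gamma$ projects with solvable kernel onto a discrete, Zariski dense subgroup $\Lambda$ of the adjoint group $\Sb$ (see Section~\ref{sec:quotient}). We call $\Lambda$ the \emph{semisimple quotient} of $\Gamma$.

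An irreducible $S$-submodule $U\subset V$ is \emph{isolated} if $\mathrm{End}_S(U)=\R$, the module $U$ occurs only once in $V$, and its dual $U^*$ does not occur in $V$. In particular, an isolated submodule is not self-dual.

\subsection*{Simplicial volume}
An open subset of a manifold is \emph{amenable} if the fundamental group of each of its components has amenable image in the fundamental group of the manifold. Our main result is the following.

\begin{mainthm}\label{thm:main}
Let $\mathsf{N}$ be a closed, complete affine $n$-manifold with a parallel pseudo-Riemannian metric, a parallel symplectic form, or a parallel complex structure. Then a finite cover of $\mathsf{N}$ has a cover of multiplicity at most $n$ by amenable open sets. In particular, the simplicial volume and all the $L^2$-Betti numbers of $\mathsf{N}$ vanish.
\end{mainthm}

The parallel structure is used only to exclude isolated submodules.

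\begin{mainthm}\label{thm:isolated}
The conclusions of Theorem~\ref{thm:main} hold for every closed, complete affine manifold $V/\Gamma$ such that $V$ has no isolated submodule under the Levi factor of $\Gamma$.
\end{mainthm}

Comments:
\begin{itemize}
\item The linear holonomy is not assumed to be irreducible or reductive, and in Theorem~\ref{thm:isolated} it need not preserve a volume form.
\item The hypothesis of Theorem~\ref{thm:isolated} is automatic when $-1$ lies in the Weyl group of the complexification of $S$, since then all $S$-modules are self-dual.
\item Closed aspherical manifolds of dimension at least $2$ with hyperbolic fundamental group have positive simplicial volume \cite{Min}, and so do closed locally symmetric spaces of non-compact type \cites{LS,Bu}. Hence none of them admits a complete flat pseudo-Riemannian metric, of any signature.
\item We do not prove the Auslander conjecture, and we do not settle the conjecture of \cite{BCL} for all complete affine manifolds. Our estimates are too weak for isolated submodules, such as a single copy of the standard representation of $\mathrm{SL}(k,\R)$ for large $k$. See Remark~\ref{rmk:isolated}.
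\end{itemize}

\subsection*{Proper actions on \texorpdfstring{$\R^{p,q}$}{R(p,q)}}
Cocompactness plays a small role in the argument. Without it, we obtain a vanishing range that depends only on the index of the metric.

\begin{mainthm}\label{thm:proper}
Let $\Gamma$ be a properly discontinuous group of isometries of $\R^{p,q}$, where $p\ge q$. Then Gromov's $\ell^1$-seminorm vanishes on $H_d(\Gamma;\R)$ for every $d>2q$.
\end{mainthm}

Comments:
\begin{itemize}
\item Danciger, Gu\'eritaud, and Kassel \cite{DGK} showed that every right-angled Coxeter group acts properly on some $\R^{p,q}$. So the seminorm can be non-zero in low degree.
\item If the fundamental group of a closed negatively curved $d$-manifold acts properly by isometries on $\R^{p,q}$, then $q\ge d/2$, however large $p$ is. Cohomological dimension alone gives only $p+q\ge d$.
\end{itemize}

\subsection*{Homology and entropy in \texorpdfstring{$\SO(p,q)$}{SO(p,q)}}
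Let $S<\mathrm{GL}(V)$ be a connected semisimple group, with Cartan decomposition $\mf{s}=\mf{k}\oplus\mf{p}$, symmetric space $X$, and basepoint $o\in X$. For $\gamma$ in $S$ or in $\Sb$, define $B_\gamma\in\mf{p}$ by $\gamma o=\exp(B_\gamma)o$. For a real $S$-module $W$ and $B\in\mf{p}$, let $\omega_W(B)$ be the sum of the positive eigenvalues of $B$ on $W$. The \emph{entropy} of a discrete subgroup $\Lambda$ is
\[
\delta_V(\Lambda):=\inf\Big\{s>0 \ \Big|\ \sum_{\gamma\in\Lambda}e^{-s\,\omega_V(B_\gamma)}<\infty\Big\}.
\]

\begin{mainthm}\label{thm:kapovich}
Let $V=\R^{p,q}$, with $p\ge q\ge1$ and $p+q\ge3$, and let $\Lambda<\SO_0(p,q)$ be discrete and torsion-free. If
\[
d>q\,(\delta_V(\Lambda)+1),
\]
then every class in $H_d(X/\Lambda;\R)$ is represented by cycles of arbitrarily small volume, and it has zero $\ell^1$-seminorm.
\end{mainthm}

Comments:
\begin{itemize}
\item For $q=1$, $\delta_V$ is the usual critical exponent and the statement is due to Kapovich \cite{Kap}. Connell, Farb, and McReynolds \cite{CFM} treated other spaces of rank one. The natural flow of Connell, McReynolds, and Wang \cite{CMW} gives results of this kind in non-positive curvature, in terms of a critical index defined by Hessians of Busemann functions.
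\item The range is sharp for every $q$. A product of $q$ torsion-free uniform lattices of $\SO_0(m,1)$, embedded block-diagonally in $\SO_0(qm,q)$, has entropy $m-1$. Its fundamental class has degree $qm$ and positive seminorm.
\end{itemize}

\subsection*{Entropy and natural maps}
Two statements are behind all of the above. The first one is the only place where we use the geometry of the affine action, apart from the fact that it has no fixed points.

\begin{mainthm}\label{thm:entropy}
The semisimple quotient $\Lambda$ of a finitely generated, properly discontinuous subgroup of $\Aff(V)$ satisfies $\delta_V(\Lambda)\le1$.
\end{mainthm}

The second one turns an entropy bound into a map that shrinks volumes. Let $R$ be a finite-dimensional complex representation of $\mf{s}$, with a Hermitian product for which $\mf{k}$ acts by skew-Hermitian operators and $\mf{p}$ by Hermitian ones. Denote by $B_R$ the action of $B$ and by $\tau=\mathrm{tr}/\dim R$ the normalized trace. For $B\in\mf{p}$ we set
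\[
|B|_R:=\tau\big((2B_R)^2\big)^{1/2},\qquad \ell_R(B):=\|2B_R\|_{\mathrm{op}} .
\]
When $|\bullet|_R$ is a norm, it defines an invariant Riemannian metric on $X$, for which $d(o,\gamma o)=|B_\gamma|_R$. We write $\|\bullet\|_1$ for the sum of the singular values of a linear map between Euclidean spaces.

\begin{mainthm}\label{thm:map}
Assume that $|\bullet|_R$ is a norm. Let $\Lambda<\Sb$ be discrete, and let $a,b\ge0$ be such that
\[
\ell_R\le b\,|\bullet|_R \ \text{ on $\mf{p}$},\qquad \sum_{\gamma\in\Lambda}e^{\,\ell_R(B_\gamma)-a|B_\gamma|_R}<\infty .
\]
Then there is a $\Lambda$-equivariant $C^1$ map $f:X\to X$ with $\|df_x\|_1\le ab$ for all $x\in X$.
\end{mainthm}

Comments:
\begin{itemize}
\item The map $f$ is a variant of the natural map of Besson, Courtois, and Gallot \cite{BCG}, and the idea of iterating such a map on a cycle is Kapovich's \cite{Kap}. In higher rank, Hessians of Busemann functions have large kernels, which makes the usual barycenter hard to estimate (see Connell and Farb \cite{CF}). We replace it with the projection to $X$ of a sum of positive operators on $R$. Linear combinations of positive matrices were already used by Savage \cite{Sav} to straighten simplices.
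\item The representation $R$ is a free parameter. We use spinors for metrics, the full exterior algebra for complex structures, and the exterior power of degree $\lceil n/8\rceil$ for symplectic forms.
\end{itemize}

\section{Natural maps}

This section contains the proof of Theorem~\ref{thm:map} and its topological consequences. Throughout, $X$ carries the metric defined by $|\bullet|_R$.

\subsection{Positive operators}
Let $\mc{P}$ be the open cone of positive definite Hermitian operators on $R$, with the Riemannian metric
\[
|Y|_M^2=\tau(M^{-1}YM^{-1}Y),\qquad M\in\mc{P}.
\]
It is a simply connected symmetric space of non-positive curvature, and $\mathrm{GL}(R)$ acts on it isometrically by $M\mapsto gMg^*$. The geodesics through the identity $I$ are the curves $t\mapsto\exp(tY)$.

The map $\exp(B)o\mapsto\exp(2B_R)$ is a totally geodesic isometric embedding of $X$ in $\mc{P}$, and we identify $X$ with its image. Thus $o=I$ and $T_IX=\{2B_R\mid B\in\mf{p}\}$. Lifting $\sigma\in\Sb$ to the universal cover, we find $\sigma_R\in\mathrm{GL}(R)$ such that $\sigma x=\sigma_R\,x\,\sigma_R^*$ for all $x\in X$.

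Let $\pi:\mc{P}\to X$ be the nearest point projection. It is smooth, because the normal exponential map of $X$ is a diffeomorphism, and it satisfies $\pi(\sigma_RM\sigma_R^*)=\sigma\pi(M)$. Its derivative in positive directions is controlled by a linear functional.

\begin{lem}\label{lem:projection}
Assume that $\ell_R\le b\,|\bullet|_R$. For every $M\in\mc{P}$ and every positive semidefinite operator $Y$ we have
\[
|d\pi_M(Y)|\le b\,\tau(M^{-1}Y).
\]
\end{lem}

\begin{proof}
Both sides are unchanged when we apply some $\sigma_R$ to $M$ and $Y$, so we may assume that $\pi(M)=I$. For $\xi\in T_IX$ and $M'\in\mc{P}$, set $\Phi(\xi,M'):=\frac12d(\exp\xi,M')^2$. This function is smooth. By the first variation formula and by non-positivity of the curvature,
\[
\partial_\xi\Phi(0,M')(Z)=-\tau(Z\log M'),\qquad \partial_\xi^2\Phi(0,M')(Z,Z)\ge|Z|^2
\]
for all $Z\in T_IX$.

Write $\pi(M+tY)=\exp\xi(t)$, so that $\xi(0)=0$ and $Z:=\xi'(0)=d\pi_M(Y)$. We differentiate the identity $\partial_\xi\Phi(\xi(t),M+tY)(Z)=0$ at $t=0$ and get
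\[
|Z|^2\le\partial^2_\xi\Phi(0,M)(Z,Z)=\tau(ZD),
\]
where
\[
D:=\frac{d}{dt}\Big|_{t=0}\log(M+tY)=\int_0^\infty(M+r)^{-1}\,Y\,(M+r)^{-1}\,dr .
\]
The integral shows that $D$ is positive semidefinite and that $\tau(D)=\tau(M^{-1}Y)$. Therefore
\[
|Z|^2\le\|Z\|_{\mathrm{op}}\,\tau(D)\le b\,|Z|\,\tau(M^{-1}Y),
\]
where the second inequality uses that $Z$ lies in $T_IX$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:map}}
For $\gamma\in\Lambda$, let $P_\gamma\in\mc{P}$ be the operator that represents the point $\gamma o$. For $x\in X$ define
\[
w_\gamma(x):=\exp\Big(-a\sqrt{1+d(x,\gamma o)^2}\Big),\qquad M(x):=\sum_{\gamma\in\Lambda}w_\gamma(x)\,P_\gamma .
\]
We have
\[
\|P_\gamma\|_{\mathrm{op}}\le e^{\ell_R(B_\gamma)},\qquad w_\gamma(x)\le e^{a\,d(x,o)}e^{-a|B_\gamma|_R},\qquad |dw_\gamma|\le a\,w_\gamma .
\]
Hence the series and its first derivatives converge locally uniformly, and $M:X\to\mc{P}$ is of class $C^1$. Reindexing the sum gives $M(\gamma x)=\gamma_RM(x)\gamma_R^*$. So the map $f:=\pi\circ M$ is $\Lambda$-equivariant.

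The differential of $f$ is a sum of maps of rank at most one:
\[
df_x=\sum_{\gamma\in\Lambda}(dw_\gamma)_x\otimes d\pi_{M(x)}(P_\gamma).
\]
By the triangle inequality for $\|\bullet\|_1$ and Lemma~\ref{lem:projection},
\[
\|df_x\|_1\le\sum_{\gamma\in\Lambda}a\,w_\gamma(x)\cdot b\,\tau\big(M(x)^{-1}P_\gamma\big)=ab\,\tau\big(M(x)^{-1}M(x)\big)=ab .
\]
This proves the theorem. \qed

\subsection{Volume contraction and collapse}
We rely on the following known results.
\begin{enumerate}[(i)]
\item\label{it:mass} On a complete Riemannian manifold with Ricci curvature bounded from below, the $\ell^1$-seminorm of a homology class is at most a constant times the volume of any cycle that represents it (Gromov \cite[\S2.5]{Gr}).
\item\label{it:mapping} A surjective homomorphism with amenable kernel preserves the $\ell^1$-seminorm on real homology (Gromov \cite[\S3.1]{Gr}).
\item\label{it:width} Every closed Riemannian $d$-manifold $(\mathsf{N},g)$ has a continuous map to a simplicial complex of dimension $d-1$ whose fibers have diameter at most $C_d\,\mathrm{vol}(\mathsf{N},g)^{1/d}$ (Guth \cite{Gu}).
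\item\label{it:margulis} There is $\ep_X>0$ such that, for every discrete group of isometries of $X$ and every $x\in X$, the elements that move $x$ by at most $\ep_X$ generate a virtually nilpotent group (the Margulis lemma).
\end{enumerate}

\begin{pro}\label{pro:collapse}
Let $\theta:\Gamma\to\Sb$ be a homomorphism with amenable kernel and discrete, torsion-free image $\Lambda$. Let $f:X\to X$ be a $\Lambda$-equivariant $C^1$ map with $\|df\|_1\le c$, and let $d>c$ be an integer. Then:
\begin{enumerate}
\item Every class in $H_d(X/\Lambda;\R)$ is represented by cycles of arbitrarily small volume.
\item The $\ell^1$-seminorm vanishes on $H_d(\Gamma;\R)$.
\item If $\Gamma$ is the fundamental group of a closed smooth $d$-manifold $\mathsf{N}$, then $\mathsf{N}$ has a cover of multiplicity at most $d$ by amenable open sets.
\end{enumerate}
\end{pro}

\begin{proof}
By the inequality of arithmetic and geometric means, the product of the $d$ largest singular values of $df_x$ is at most $(c/d)^d<1$. So the iterate $f^k$ multiplies $d$-dimensional volumes by at most $(c/d)^{dk}$. The geodesic homotopy between $f^k$ and the identity is equivariant, which proves (1). Property (2) follows from (1), \ref{it:mass}, and \ref{it:mapping}.

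For (3), choose a smooth $\theta$-equivariant map $u:\widetilde{\mathsf{N}}\to X$, which exists because $X$ is contractible. The pull-back of the metric of $X$ by $u_k:=f^k\circ u$ is a continuous semidefinite tensor on $\mathsf{N}$, and its volume tends to zero. We can therefore find smooth Riemannian metrics $g_k$ on $\mathsf{N}$ for which $u_k$ is $1$-Lipschitz and $\mathrm{vol}(\mathsf{N},g_k)\to0$.

Take $k$ large and apply \ref{it:width}. The preimages of the open stars of a fine subdivision form an open cover of $\mathsf{N}$ of multiplicity at most $d$, and each of its members lies in a ball of radius $\ep_X/3$. The image in $\Gamma$ of the fundamental group of such a ball is generated by loops of length at most $\ep_X$ based at the center. Since $u_k$ is $1$-Lipschitz, \ref{it:margulis} shows that $\theta$ maps this subgroup to a virtually nilpotent group. The kernel of $\theta$ is amenable, so the subgroup is amenable as well.
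\end{proof}

\section{Entropy of proper affine actions}

We now prove Theorem~\ref{thm:entropy}. We estimate in two ways the entropy of suitable random walks on $\Gamma$: from above by packing ellipsoids in $V$, and from below through the action on the flag manifold of $\Sb$.

\subsection{The semisimple quotient}\label{sec:quotient}
Let $\Gamma<\Aff(V)$ be finitely generated and properly discontinuous. Let $G$ be the identity component of the group of real points of its Zariski closure. Replacing $\Gamma$ with a subgroup of finite index does not change $G$, so we assume that $\Gamma<G$.

Write $G=S\,G_r$, where $G_r$ is the solvable radical and $S$ is the Levi factor, and let $\theta:G\to\Sb$ be the projection. Its kernel is solvable and $\Lambda:=\theta(\Gamma)$ is Zariski dense. By a theorem of Auslander \cite[Theorem~8.24]{Rag}, the closure of the image of a discrete subgroup in $G/G_r$ has solvable identity component. In our case the Lie algebra of this component is invariant under $\Lambda$, so it is a solvable ideal of $\mf{s}$, and it vanishes. Thus $\Lambda$ is discrete. By Selberg's lemma, after passing again to a subgroup of finite index, both $\Gamma$ and $\Lambda$ are torsion-free.

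We write $\omega(\sigma):=\omega_V(B_\sigma)$ for $\sigma\in\Sb$. Choose a scalar product on $V$ for which $\mf{k}$ is skew-symmetric and $\mf{p}$ is symmetric, and denote by $s_i(g)$ the singular values of the linear part of $g$. If $\tilde\sigma\in S$ lifts $\sigma$, then $\det\tilde\sigma=1$ and
\[
\omega(\sigma)=\sum_i\log^+s_i(\tilde\sigma)=\sum_i\log^-s_i(\tilde\sigma),
\]
where $\log^{\pm}t=\max\{\pm\log t,0\}$. The first sum is the logarithm of the norm of $\tilde\sigma$ on the exterior algebra of $V$. Hence $\omega$ is subadditive, and $\omega(\sigma^{-1})=\omega(\sigma)$.

\subsection{Proof of Theorem~\ref{thm:entropy}}
If $S$ is compact, then $\Lambda$ is finite and there is nothing to prove. So we assume that $S$ is not compact.

Let $m$ be a finitely supported probability measure on $\Gamma$, and let $g_k=\gamma_k\cdots\gamma_1$ be a product of independent elements of law $m$. We denote by $H$ the Shannon entropy, by $h(m):=\lim H(g_k)/k$ the entropy of the walk, and by $\chi_1\ge\dots\ge\chi_n$ the Lyapunov exponents of its linear part. We will use twice that the Lyapunov spectrum of a block triangular random product is the union, with multiplicities, of the spectra of its diagonal blocks (see Hennion \cite{Hen}).

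The upper bound is an affine counterpart of Ruelle's inequality \cite{Ru}.

\begin{pro}\label{pro:upper}
We have $h(m)\le\chi^-(m):=\sum_i\max\{-\chi_i,0\}$.
\end{pro}

For the lower bound, fix a Cartan decomposition $\Sb=K\exp(\mf{a}^+)K$, with Cartan projection $\mu:\Sb\to\mf{a}^+$, and give $\mf{a}$ the Killing norm. Let $P$ be the corresponding minimal parabolic subgroup and $\mc{F}=\Sb/P$ the flag manifold. A non-empty subset $E\subset\Lambda$ is a \emph{cell} if $\mu(E)$ has diameter at most $1$. Cells are finite, and the inverse of a cell is a cell.

\begin{pro}\label{pro:lower}
For every $\ep\in(0,1)$ there are a finite set $F\subset\Lambda$ and $C>0$ with the following property. Let $E$ be a cell. Let $\gamma,\varphi,\eta$ be independent random variables, where $\gamma$ is uniform in $E$, $\varphi$ is uniform in $F$, and $\eta$ takes finitely many values in $\mc{F}$. Then
\[
H(\gamma\varphi\eta)\ge H(\eta)+(1-\ep)\log|E|-C .
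\]
\end{pro}

We first deduce the theorem from these two statements.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Fix $\ep$, take $F$ as in Proposition~\ref{pro:lower}, and choose a lift to $\Gamma$ of each element of $F$. Let $E$ be a cell, set $T:=\max_E\omega$, and lift each element of $E$ as well. The constants below do not depend on $E$ or on its lift. Let $m$ be the law of
\[
\gamma\,\varphi\,(\gamma')^{-1}\varphi' ,
\]
where the four factors are independent, $\gamma,\gamma'$ are uniform in the lift of $E$, and $\varphi,\varphi'$ are uniform in the lift of $F$.

Fix $\eta_0\in\mc{F}$. Applying Proposition~\ref{pro:lower} alternately to $E^{-1}$ and to $E$, we get $H(g_k)\ge H(\theta(g_k)\eta_0)\ge 2k((1-\ep)\log|E|-C)$. Hence
\begin{equation}\label{eq:lower}
h(m)\ge2(1-\ep)\log|E|-2C .
\end{equation}

Next we bound $\chi^-(m)$. Let $V_1,\dots,V_r$ be the composition factors of $V$ under the linear part of $G$. Their direct sum is isomorphic to $V$ as an $S$-module. Consider the homomorphisms
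\[
c_j:G\to\R,\qquad c_j(g):=\frac{\log|\det(g|_{V_j})|}{\dim V_j}.
\]
Since $V_j$ is irreducible, the radical $G_r$ acts on it by elements of the division algebra $\mathrm{End}_G(V_j)$, in which the elements of determinant $\pm1$ form a compact group. So, if $g\in\sigma G_r$ with $\sigma\in S$, the singular values of $g|_{V_j}$ agree with those of $e^{c_j(g)}\sigma|_{V_j}$ up to a bounded factor. It follows that
\[
\sum_{j}\sum_i\log^-s_i(g|_{V_j})\le\omega(\theta(g))+n\sum_j|c_j(g)|+C_0
\]
for all $g\in G$. We apply this to $g_k$, divide by $k$, and let $k\to\infty$. By subadditivity of $\omega$ and the law of large numbers,
\begin{equation}\label{eq:upper}
\chi^-(m)\le\int\omega\circ\theta\,dm+n\sum_j\Big|\int c_j\,dm\Big|\le 2T+C_1 .
\end{equation}
In the last step we used that $\gamma$ and $\gamma'$ have the same law, so that their contributions to $\int c_j\,dm$ cancel.

Proposition~\ref{pro:upper}, \eqref{eq:lower}, and \eqref{eq:upper} give $|E|\le C_2\,e^{T/(1-\ep)}$. Finally, tile $\mf{a}$ by cubes of diameter $1$. This partitions $\Lambda$ into cells. Since $\omega_V$ is a norm on $\mf{a}$, the function $\omega$ varies by a bounded amount on each cell, and the number of cells with $\max\omega\le T$ grows polynomially in $T$. Hence $\sum_{\gamma\in\Lambda}e^{-s\omega(\gamma)}$ converges for $s>1/(1-\ep)$. As $\ep$ is arbitrary, $\delta_V(\Lambda)\le1$.
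\end{proof}

\subsection{Upper bound for the entropy}
We denote by $\mathbb{B}(r)$ the closed ball of radius $r$ around the origin of $V$.

\begin{proof}[Proof of Proposition~\ref{pro:upper}]
Let $\Aff(V)$ act linearly on $V\oplus\R$, so that $g(x,1)=(gx,1)$. On this space the exponents of the walk are $\chi_1,\dots,\chi_n$ and $0$. Let $l$ be the number of indices $i$ with $\chi_i\le0$. By Oseledets' theorem, almost surely $\frac1k\log s_i(g_k)\to\chi_i$ for all $i$, and the subspace
\[
\Big\{v\in V\oplus\R\ \Big|\ \limsup_{k\to\infty}\tfrac1k\log|g_kv|\le0\Big\}
\]
has dimension $l+1$, while its intersection with $V$ has dimension $l$. So this subspace contains a vector $(x,1)$. In other words, almost surely some point $x\in V$ has a subexponential trajectory.

Fix $\ep>0$. By the above, there is $r>0$ such that, for all large $k$, with probability at least $1-\ep$ the element $g_k$ belongs to
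\[
A_k:=\Big\{g\in\Gamma\ \Big|\ g\mathbb{B}(r)\cap\mathbb{B}(e^{\ep k})\neq\emptyset,\ \ \prod_i\min\{s_i(g),1\}\ge e^{-k(\chi^-(m)+\ep)}\Big\}.
\]
Let $g\in A_k$, and pick $x\in\mathbb{B}(r)$ with $gx\in\mathbb{B}(e^{\ep k})$. The set $g\mathbb{B}(r+1)\cap\mathbb{B}(e^{\ep k}+1)$ contains an ellipsoid with center $gx$ and semi-axes $\min\{s_i(g),1\}$. By proper discontinuity, there is a number $C_r$ such that each point of $V$ lies in at most $C_r$ of the sets $g\mathbb{B}(r+1)$, $g\in\Gamma$. Comparing volumes, we obtain
\[
|A_k|\le C_r\,(e^{\ep k}+1)^n\,e^{k(\chi^-(m)+\ep)} .
\]
Conditioning on whether $g_k$ lies in $A_k$ gives
\[
H(g_k)\le\log2+\log|A_k|+\ep k\log|\mathrm{supp}\,m| .
\]
Thus $h(m)\le\chi^-(m)+\ep(n+1+\log|\mathrm{supp}\,m|)$ for every $\ep>0$.
\end{proof}

\subsection{Lower bound for the entropy}
The two claims in the next proof are variations on the finite sets of Abels, Margulis, and Soifer \cite{AMS1} and on the generic products of Quint \cite{Q}.

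\begin{proof}[Proof of Proposition~\ref{pro:lower}]
Let $N^-$ be the unipotent radical of the parabolic subgroup opposite to $P$, so that $N^-P$ is the open Bruhat cell. We write $\gamma=k_\gamma a_\gamma k_\gamma'$, with $k_\gamma,k'_\gamma\in K$ and $a_\gamma=\exp\mu(\gamma)$.

\begin{claimA}
There are a finite set $F\subset\Lambda$ and a compact set $Q\subset N^-$ such that, for all $k\in K$ and $\eta\in\mc{F}$, we have $k\varphi\eta\in QP/P$ for at least $(1-\ep)|F|$ elements $\varphi\in F$.
\end{claimA}

\begin{proof}[Proof of Claim A]
Let $\mf{n}$ be the sum of the positive root spaces, and let $\Delta(g)$ be the determinant of the diagonal block of $\mathrm{Ad}(g)$ corresponding to $\mf{n}$ in the root space decomposition. By the Bruhat decomposition, $N^-P=\{\Delta\ne0\}$. The functions $g\mapsto\Delta(kgk')$, for $k,k'\in K$, are non-zero elements of a finite-dimensional space $\mc{W}$ of regular functions on $\Sb$. We include the constants in $\mc{W}$, so that $D:=\dim\mc{W}\ge2$.

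The group $\Lambda$ is Zariski dense in a connected group, so it is not covered by the zero sets of finitely many non-zero elements of $\mc{W}$. We can therefore choose, one element at a time, a set $F\subset\Lambda$ with $|F|\ge D/\ep$ such that the evaluations at any $D$ or fewer points of $F$ are linearly independent in $\mc{W}^*$. A non-zero function in $\mc{W}$ then vanishes at fewer than $D$ points of $F$.

So the $D$-th smallest of the numbers $|\Delta(k\varphi k')|$, $\varphi\in F$, is a positive continuous function of $(k,k')\in K\times K$. Let $c>0$ be its minimum. The image of $\{g\in KFK\mid|\Delta(g)|\ge c\}$ in $\mc{F}$ is a compact subset of $N^-P/P$, hence of the form $QP/P$ with $Q$ compact. Every flag can be written as $k'P$, and the claim follows.
\end{proof}

\begin{claimB}
There is $C'\ge1$ such that, for every cell $E$ and every $\xi\in\mc{F}$, at most $C'$ elements $\gamma\in E$ satisfy $k'_\gamma\gamma^{-1}\xi\in QP/P$.
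\end{claimB}

\begin{proof}[Proof of Claim B]
Write $\xi=k_\xi P$ with $k_\xi\in K$. The condition says that $a_\gamma^{-1}k_\gamma^{-1}k_\xi P=uP$ for some $u\in Q$. So there is $y\in P$ with
\[
k_\gamma^{-1}k_\xi=(a_\gamma ua_\gamma^{-1})\,y .
\]
Conjugation by $a_\gamma$ does not expand $N^-$. Hence $a_\gamma ua_\gamma^{-1}$, and therefore $y$, lies in a compact set that depends only on $Q$. Conjugation by $a_\gamma^{-1}$ does not expand $P$, so the element
\[
(k_\gamma a_\gamma)^{-1}k_\xi a_\gamma=u\,(a_\gamma^{-1}ya_\gamma)
\]
also lies in a compact set that depends only on $Q$. This means that $\gamma o=k_\gamma a_\gamma o$ is at bounded distance from $k_\xi a_\gamma o$. As $\gamma$ varies in a cell, the points $k_\xi a_\gamma o$ stay at bounded distance from each other. So any two elements $\gamma_1,\gamma_2$ as in the claim have $d(o,\gamma_1^{-1}\gamma_2o)$ bounded in terms of $Q$, and we conclude by discreteness of $\Lambda$.
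\end{proof}

Now set $\xi:=\gamma\varphi\eta$. By Claim A and independence, the event
\[
k'_\gamma\gamma^{-1}\xi=k'_\gamma\varphi\eta\in QP/P
\]
has probability at least $1-\ep$. On this event, by Claim B, $\gamma$ belongs to a set of size at most $C'$ that is determined by $\xi$. Hence
\[
H(\gamma\mid\xi)\le\log2+\log C'+\ep\log|E| .
\]
On the other hand, $H(\xi\mid\gamma)\ge H(\xi\mid\gamma,\varphi)=H(\eta)$. We conclude that
\[
H(\xi)=H(\xi\mid\gamma)+H(\gamma)-H(\gamma\mid\xi)\ge H(\eta)+(1-\ep)\log|E|-\log(2C') . \qedhere
\]
\end{proof}

\section{Spinors and exterior powers}

To combine Theorems~\ref{thm:entropy} and \ref{thm:map}, we need a representation $R$ for which the product $ab$ is smaller than $n$. We build it one summand of $V$ at a time, using a quantity that bounds $ab$ from above and is subadditive under direct sums.

\begin{dfn}[Cost]
Let $W$ be a real $S$-module. A pair $(a,b)$ of non-negative numbers is \emph{admissible} for $W$ if there is a representation $R$ of $\mf{s}$ such that
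\[
\ell_R\le b\,|\bullet|_R,\qquad \ell_R+\omega_W\le a\,|\bullet|_R
\]
on $\mf{p}$. The \emph{cost} $\kappa(W)$ is the infimum of $a^2/4+b^2$ over all admissible pairs.
\end{dfn}

\begin{lem}\label{lem:sum}
We have $\kappa(W\oplus W')\le\kappa(W)+\kappa(W')$.
\end{lem}

\begin{proof}
Let $(a,b)$ and $(a',b')$ be admissible for $W$ and $W'$, with representations $R$ and $R'$. Since $\mf{s}$ acts by traceless operators,
\[
|B|^2_{R\otimes R'}=|B|_R^2+|B|_{R'}^2 .
\]
Moreover $\ell_{R\otimes R'}\le\ell_R+\ell_{R'}$ and $\omega_{W\oplus W'}=\omega_W+\omega_{W'}$. By the Cauchy-Schwarz inequality, the pair $(\sqrt{a^2+a'^2},\sqrt{b^2+b'^2})$ is admissible for $W\oplus W'$.
\end{proof}

Every $B\in\mf{p}$ acts on $W$ as a traceless operator which is diagonalizable over $\R$. We denote by $r(W)\le\dim W$ the largest rank of these operators.

\begin{lem}\label{lem:blocks}
Let $W$ be a non-zero real $S$-module.
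\begin{enumerate}
\item If $W$ has an invariant non-degenerate quadratic form, then $(2\sqrt{t},\sqrt{t})$ is admissible, where $t=r(W)/2$. In particular $\kappa(W)\le r(W)$.
\item The same holds if $W$ has an invariant complex structure.
\item If $W$ has an invariant symplectic form, then $\kappa(W)<\dim W$.
\item If $W$ is the sum of three modules, each isomorphic to a fixed module $U$ or to its dual, then $\kappa(W)<\dim W$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $B\in\mf{p}$. In each case we list eigenvalues with multiplicity, and we write $|\mu|^2=\sum_i\mu_i^2$.

\smallskip
\noindent{\bf Case (1).} The eigenvalues of $B$ on $W$ are $\pm\mu_1,\dots,\pm\mu_k$, together with an extra zero if $\dim W$ is odd. At most $t$ of the $\mu_i$ are non-zero. Let $R$ be the spin representation of $\mf{so}(W\otimes\C)$, of dimension $2^k$. The eigenvalues of $2B_R$ are the $2^k$ sums $\pm\mu_1\pm\dots\pm\mu_k$. Hence
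\begin{equation}\label{eq:signs}
|B|_R=|\mu|,\qquad \ell_R(B)=\sum_i|\mu_i| .
\end{equation}
We also have $\omega_W(B)=\sum_i|\mu_i|\le\sqrt{t}\,|\mu|$, and the statement follows.

\smallskip
\noindent{\bf Case (2).} Regard $W$ as a complex vector space, and let $\mu_1,\dots,\mu_k$ be the eigenvalues of $B$ on it. They are real, their sum is zero, and at most $t$ of them are non-zero. Each one occurs twice over $\R$, so $\omega_W(B)=\sum_i|\mu_i|$. Let $R$ be the complex exterior algebra of $W$. The eigenvalues of $2B_R$ are
\[
2\sum_{i\in J}\mu_i=\sum_{i\in J}\mu_i-\sum_{i\notin J}\mu_i,\qquad J\subset\{1,\dots,k\}.
\]
So \eqref{eq:signs} holds, and we conclude as before.

\smallskip
\noindent{\bf Case (3).} Let $\dim W=2k$, and let $\pm\mu_1,\dots,\pm\mu_k$ be the eigenvalues of $B$, with $\mu_1\ge\dots\ge\mu_k\ge0$. Take $R=\ext^j(W\otimes\C)$ with $j=\lceil k/4\rceil$. The eigenvalues of $B_R$ are the sums of $j$ of the $2k$ numbers $\pm\mu_i$. Averaging their squares gives
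\[
|B|_R^2=v\,|\mu|^2,\qquad v:=\frac{4j(2k-j)}{k(2k-1)} .
\]
Furthermore,
\begin{align*}
\ell_R(B)&=2\sum_{i\le j}\mu_i\le2\sqrt{j}\,|\mu|,\\
\ell_R(B)+\omega_W(B)&=3\sum_{i\le j}\mu_i+\sum_{i>j}\mu_i\le\sqrt{k+8j}\,|\mu| .
\end{align*}
So we can take $a^2=(k+8j)/v$ and $b^2=4j/v$, and
\[
\kappa(W)\le\frac{(k+24j)\,k\,(2k-1)}{16j(2k-j)} .
\]
The right hand side is smaller than $2k$ if and only if $2(k-4j)^2<k+24j$. This holds because $|k-4j|\le3$ and $k+24j\ge25$.

\smallskip
\noindent{\bf Case (4).} Let $\mu_1,\dots,\mu_k$ be the eigenvalues of $B$ on $U$, and let $R$ be the exterior algebra of $U\otimes\C$. As in Case (2), \eqref{eq:signs} holds. Since $\omega_U=\omega_{U^*}$, we have $\omega_W(B)=\frac32\sum_i|\mu_i|$. So $(\frac52\sqrt k,\sqrt k)$ is admissible, and $\kappa(W)\le\frac{41}{16}k<3k$.
\end{proof}

\begin{pro}\label{pro:cost}
If $V$ has no isolated submodule and $r(V)<n$, then $\kappa(V)<n$.
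\end{pro}

\begin{proof}
Decompose $V$ into irreducible summands $U$. If $\mathrm{End}_S(U)\ne\R$, then $U$ has an invariant complex structure. If $\mathrm{End}_S(U)=\R$ and $U\cong U^*$, then $U$ has an invariant non-degenerate bilinear form, which is symmetric or skew-symmetric.

For any other $U$, our hypothesis says that at least two summands are isomorphic to $U$ or to $U^*$. We arrange these summands in pairs and at most one triple. The pairs $U\oplus U$ and $U^*\oplus U^*$ have invariant complex structures, and $U\oplus U^*$ has an invariant non-degenerate quadratic form.

Thus $V=\bigoplus_iW_i$, where each $W_i$ falls under one of the cases of Lemma~\ref{lem:blocks}, and $\kappa(V)\le\sum_i\kappa(W_i)$ by Lemma~\ref{lem:sum}. If Case (3) or Case (4) occurs, this sum is smaller than $n$. Otherwise it is at most $\sum_ir(W_i)$. Each $r(W_i)$ is attained on a dense open subset of $\mf{p}$, so $\sum_ir(W_i)=r(V)<n$.
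\end{proof}

\begin{rmk}\label{rmk:isolated}
For an isolated submodule of dimension $k$, the exterior algebra gives the admissible pair $(\frac32\sqrt k,\sqrt k)$. Its product is $\frac32k$, whereas we would need at most $k$. This is the only step at which the hypothesis of Theorem~\ref{thm:isolated} is used.
\end{rmk}

\section{Vanishing}

It remains to assemble the previous results. The following statement is common to Theorems~\ref{thm:isolated} and \ref{thm:proper}.

\begin{lem}\label{lem:assemble}
Let $\Gamma<\Aff(V)$ and $\theta:\Gamma\to\Lambda$ be as in Section~\ref{sec:quotient}, and let $(a,b)$ be admissible for $V$. Then the conclusions of Proposition~\ref{pro:collapse} hold for every integer $d>ab$.
\end{lem}

\begin{proof}
Let $R$ be a representation as in the definition of admissibility. Since $S$ acts faithfully on $V$ and $\omega_V\le a\,|\bullet|_R$, the function $|\bullet|_R$ is a norm on $\mf{p}$. Choose $s>1$ with $sab<d$. We have $\ell_R+s\,\omega_V\le sa\,|\bullet|_R$, so Theorem~\ref{thm:entropy} gives
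\[
\sum_{\gamma\in\Lambda}e^{\,\ell_R(B_\gamma)-sa|B_\gamma|_R}\le\sum_{\gamma\in\Lambda}e^{-s\,\omega_V(B_\gamma)}<\infty .
\]
By Theorem~\ref{thm:map}, there is an equivariant map $f$ with $\|df\|_1\le sab<d$. The kernel of $\theta$ is solvable, so Proposition~\ref{pro:collapse} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:isolated}}
After passing to a finite cover, we may assume that $\mathsf{N}=V/\Gamma$ is orientable and that $\Gamma$ is as in Section~\ref{sec:quotient}. An affine map whose linear part does not have the eigenvalue $1$ has a fixed point. Since $\Gamma$ acts freely, the linear part of each of its elements has the eigenvalue $1$. This condition is Zariski closed, so it holds for $\exp(B)$ for all $B\in\mf{p}$. Hence $r(V)<n$.

By Proposition~\ref{pro:cost}, there is an admissible pair with
\[
ab\le\frac{a^2}{4}+b^2<n .
\]
Lemma~\ref{lem:assemble}, with $d=n$, provides a cover of $\mathsf{N}$ of multiplicity at most $n$ by amenable open sets. A closed $n$-manifold with such a cover has zero simplicial volume, by Gromov's vanishing theorem \cite[\S3.1]{Gr}. If it is aspherical, as $\mathsf{N}$ is, then all its $L^2$-Betti numbers vanish, by a theorem of Sauer \cite{Sau}. Both invariants are multiplicative under finite covers. \qed

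\subsection{Proof of Theorem~\ref{thm:main}}
The parallel structure is preserved by the Zariski closure of $\Gamma$, and hence by $S$. If it is a metric or a symplectic form, then $V\cong V^*$, so the dual of every submodule occurs in $V$. Suppose that it is a complex structure $J$, and let $U$ be an irreducible submodule with $\mathrm{End}_S(U)=\R$. Then $JU$ is isomorphic to $U$ and different from it, so $U$ occurs at least twice. In all cases $V$ has no isolated submodule, and Theorem~\ref{thm:isolated} applies. \qed

\subsection{Proof of Theorem~\ref{thm:proper}}
Every homology class of $\Gamma$ comes from a finitely generated subgroup, and the inclusion of a subgroup of finite index is surjective on real homology. Homomorphisms do not increase the seminorm, so we may assume that $\Gamma$ is as in Section~\ref{sec:quotient}.

The Levi factor preserves the quadratic form of $V=\R^{p,q}$. For $B\in\mf{p}$, the sum of the eigenspaces with positive eigenvalue is isotropic, so $r(V)\le2q$. By Case (1) of Lemma~\ref{lem:blocks}, there is an admissible pair with $ab=r(V)\le 2q$. We conclude by Lemma~\ref{lem:assemble}. \qed

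\subsection{Proof of Theorem~\ref{thm:kapovich}}
Since $\Lambda$ is torsion-free, it embeds in the adjoint group of $\SO_0(p,q)$. Let $R$ be the spin representation. By \eqref{eq:signs}, we have $\ell_R=\omega_V\le\sqrt q\,|\bullet|_R$. Choose $s>\delta_V(\Lambda)$ with $q(s+1)<d$, and set $b=\sqrt q$ and $a=(s+1)\sqrt q$. Then $\ell_R-a\,|\bullet|_R\le-s\,\omega_V$, so the series in Theorem~\ref{thm:map} converges. We obtain an equivariant map with $\|df\|_1\le q(s+1)<d$, and the statement follows from Proposition~\ref{pro:collapse}. \qed

\end{document}
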